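\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb}
\newcommand{\E}{\mathop{\rm {\bf E}}\nolimits}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\cH}{{\cal H}}
\newcommand{\one}{{\bf 1}}
\newcommand{\name}{{\rm name}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\rule{6pt}{6pt}$\medskip}

\title{Lower bounds for predecessor searching\\ with unrestricted quantum probes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study static predecessor searching, for $n$ keys from a universe of size
$m$, when the query algorithm may probe the table in superposition. The
known quantum lower bounds, beginning with that of Sen and Venkatesh, assume
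that the probes are `address-only'. This assumption rules out operations as
basic as uncomputing a word that was read earlier.

We prove a lower bound without it. With $s\ge n$ cells of $w$ bits, every
bounded error quantum query scheme needs
\[
\Omega\left(\log\frac{\min\{\log n,\log(m/n)\}}{\log(2sw/n)}\right)
\]
probes. For universes of polynomial size this matches the deterministic upper
bound of P\u{a}tra\c{s}cu and Thorup along the whole time--space tradeoff.
For near-linear space it gives $\Omega(\log\log m)$, so van Emde Boas' query
time is optimal against arbitrary quantum queries. The same
$\Omega(\log\log m)$ bound holds for the dynamic problem with polylogarithmic
update time and no limit on space.

The proof does not use communication complexity. It rests on a probe
elimination lemma, which predicts the behaviour of a quantum query scheme
from a small classical sample of the table.
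\end{abstract}

\section{Introduction}

\subsection{The problem and the model}
Write $[m]=\{0,\ldots,m-1\}$. All logarithms are to base $2$.

\begin{definition}[Predecessor and rank parity]
Let $m>n$. A set $S\subseteq[m]$ of size $n$ is to be stored. Given
$x\in[m]$, a {\em predecessor} query asks for $\max\{y\in S:y\le x\}$, or
$-1$ if there is no such $y$. A {\em rank parity} query asks for the parity
of $|\{y\in S:y\le x\}|$.
\end{definition}

We work in Yao's cell probe model~\cite{Yao}, in the quantum version
introduced by Sen and Venkatesh~\cite{SV}.

\begin{definition}[Quantum cell probe scheme]
An $(s,w,t)$ {\em quantum cell probe scheme} stores $S$ as a classical table
$T$ of $s$ cells, each of $w$ bits. The table may be a randomised function
of $S$. A query is answered by a quantum algorithm that makes $t$ calls to
\[
O_T:\ket{j,b,z}\mapsto\ket{j,b\oplus T_j,z},
\]
where $j$ is the address register, $b$ the data register and $z$ the
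workspace. The scheme has {\em bounded error} if, for every $S$ and $x$, it
is correct with probability at least $2/3$.
\end{definition}

A scheme is {\em address-only} if, before each probe, the data register is
unentangled with the other registers and is in a state that depends on
neither $S$ nor $x$. We make no such assumption. Since a table can be padded,
we take $s\ge n$, and we put
\[
a=\log\frac{2sw}{n}\ge1,\qquad D=\min\left\{\log n,\ \log\frac mn\right\}.
\]

\subsection{Previous work}
Van Emde Boas~\cite{vEB} answered predecessor queries with $O(\log\log m)$
probes, and Willard~\cite{Willard} did so in linear space. Beame and
Fich~\cite{BF} reduced the number of probes to
$O(\log\log m/\log\log\log m)$ using polynomial space. Extending work of
Ajtai~\cite{Ajtai} and Miltersen~\cite{Mil}, they also showed this to be
optimal, as a function of $m$, for deterministic schemes.

Sen and Venkatesh~\cite{SV} sharpened the round elimination lemma of
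Miltersen, Nisan, Safra and Wigderson~\cite{MNSW}. For $s=n^{O(1)}$ and
$w=(\log m)^{O(1)}$ they obtained the bounds
$\Omega(\log\log m/\log\log\log m)$ and $\Omega(\sqrt{\log n/\log\log n})$
for randomised and for address-only quantum schemes. They left open the
problem of proving non-trivial lower bounds for general quantum query
schemes.

The classical problem was then settled by P\u{a}tra\c{s}cu and Thorup, who
found the optimal time--space tradeoff for deterministic~\cite{PT06} and
randomised~\cite{PT07} queries. For polynomial universes the answer is
$\Theta(\log(2+\log(m/n)/a))$. Their lower bound for small space uses a cell
probe elimination lemma. As they point out, the usual reduction to
communication cannot prove it, because that reduction does not distinguish
linear from polynomial space.

On the quantum side, Jain, Radhakrishnan and Sen~\cite{JRS} proved a stronger
round elimination lemma by message compression. They noted that it carries
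the sharper predecessor bounds based on compression over to address-only
schemes. Lower bounds for unrestricted quantum queries are known for
membership in the bit probe model~\cite{RSV} and for searching a sorted list
by comparisons~\cite{HNS}. Neither applies to an arbitrary table whose cells
can hold a key. For such tables we know of no earlier super-constant lower
bound for predecessor searching with unrestricted quantum probes, even in
linear space.

\subsection{Our results}

\subsubsection{The predecessor problem}
\begin{result}
Every bounded error $(s,w,t)$ quantum cell probe scheme for predecessor
searching, or for rank parity, satisfies
\[
t\ \ge\ \frac1{30}\log\frac Da-3 .
\]
\end{result}

For $m=n^{O(1)}$ this is the P\u{a}tra\c{s}cu--Thorup bound, so in polynomial
universes quantum probes save at most a constant factor, whatever the space.
For $m=n^2$, $s=n(\log n)^{O(1)}$ and $w=(\log m)^{O(1)}$ we get
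$t=\Omega(\log\log m)$.

Compared with the main theorem of~\cite{SV}, we remove the address-only
restriction and raise the bound, as a function of $m$, from
$\log\log m/\log\log\log m$ to the optimal $\log\log m$. We need a stronger
assumption on space: our bound is super-constant only when $sw=n^{1+o(1)}$.
Some such assumption is necessary for an $\Omega(\log\log m)$ bound, by the
data structure of Beame and Fich. We do not settle the case of polynomial
space together with a super-polynomial universe, where the known quantum
bounds remain address-only.

\subsubsection{Application to the dynamic problem}
\begin{result}
If each insertion changes at most $u$ cells of a classical memory, then
bounded error quantum predecessor queries need
$\Omega(\log(\log m/\log(2uw)))-O(1)$ probes, however large the memory is.
\end{result}

\subsection{Our techniques}
Round elimination needs the querier's messages to be much shorter than the
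query. An unrestricted probe sends the data register along with the address,
and that register can hold the whole query. We therefore argue directly about
the table.

Our hard instances are the recursive ones of~\cite{MNSW,PT06}. A subproblem
cuts its part of the query into blocks, and one secret block leads to one of
many smaller subproblems. From~\cite{PT06,PT07} we also take the plan of
{\em publishing} cells, in an amount that is small compared with the current
number of subproblems. Classically one publishes the cell about to be probed
and so removes the probe. A quantum probe may touch every cell, and we cannot
condition on its address without destroying interference. Two steps replace
this argument.

First, we publish a random sample of cells and use it only to estimate
{\em expectation values} of the quantum computation. These include the query
weights~\cite{BBBV} of the next probe, which tell us how to draw the next
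sample. Estimating acceptance probabilities by sampling the oracle is an idea
from work on Forrelation~\cite{Aar,AA}, and our estimator is close to the
importance sampling of Bravyi, Gosset, Grier and Schaeffer~\cite{BGGS}. The
version we need has rates fixed in advance, so that one sample serves many
queries. Its error bound charges each round only for the sampling rates of
that round and later ones.

Second, the sample handles an address only if the secret block does not
greatly increase its weight. We {\em postpone} the part of the state on the
other addresses, so that it tries the same probe again at the next level of
the recursion. The true final state is a sum over all histories of probing
and postponing. Each postponement shrinks the expected squared norm by a
large constant factor, which outweighs the number of histories. This is why a
constant number of blocks suffices, and why we lose no factor of
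$\log\log\log m$.

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} fixes notation and describes the hard instances.
Section~\ref{sec:sample} contains the sampling estimate, which
Section~\ref{sec:elim} uses to prove the probe elimination lemma. The static
and dynamic lower bounds follow in Sections~\ref{sec:pred}
and~\ref{sec:dyn}. Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum query schemes}
After deferring measurements, a query scheme acts on a finite dimensional
space $\cH$ and ends in the state
\[
\psi=U_tO_TU_{t-1}\cdots U_1O_TU_0\ket0 .
\]
The unitaries $U_i$ depend on the query but not on $T$. The answer is read
from fixed qubits of $\psi$. Let $\Pi_j$ project onto address $j$, and let
$\Pi_B=\sum_{j\in B}\Pi_j$. The only property of the oracle that we use is
that it is unitary and $O_T\Pi_j$ depends on $T$ only through $T_j$.

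\subsection{The hard instances}\label{sec:hard}
Fix integers $L\ge1$ and $d$ with
\begin{equation}\label{eq:param}
d\ge a+20L,\qquad 1024^{L+1}d\le D .
\end{equation}
Let $N=2^{\lfloor\log n\rfloor}$ and $h=512$. For $0\le r\le L$ put
\[
d_r=1024^{L-r}d,\qquad k_r=N2^{-d_r}.
\]
Define lengths by $\ell_L=0$ and $\ell_r=h(d_r-d_{r+1}+\ell_{r+1})$. Downward
induction gives $\ell_r\le1024d_r$. For $r<L$, we regard a string of length
$\ell_r$ as $h$ {\em blocks} of equal length. Put $\ell=\log k_0+\ell_0$.

\paragraph{The forest.}
There are $k_0$ roots, at level $0$, indexed by the strings of length
$\log k_0$. A node at level $r<L$ has one child for each string of length
$d_r-d_{r+1}$. Thus level $r$ has $k_r$ nodes. The nodes receive independent
random {\em labels}:
\begin{itemize}
\item A node $v$ at level $r<L$ gets a uniform $I_v\in\{1,\ldots,h\}$ and a
uniform string $\pi_v$ consisting of $I_v-1$ blocks.
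\item A leaf $v$ gets a uniform bit $\beta_v$.
\end{itemize}
The {\em name} of a root is its index. The name of child $c$ of $v$ is the
concatenation $\name(v)\,\pi_v\,c$. By induction, $|\name(v)|+\ell_r\le\ell$
at level $r$. No leaf's name is a prefix of another's.

\paragraph{The set and the query.}
For each leaf $v$, let $\nu$ be its name padded with zeroes to $\ell$ bits.
Put the $(\ell+2)$-bit key $\nu00$ in $S$. If $\beta_v=0$, add $\nu01$. If
$\beta_v=1$, add $\name(v)$ padded with ones to $\ell+2$ bits. This gives
$2k_L\le n$ keys. Complete $S$ to size $n$ with the smallest integers that
are at least $2^{\ell+2}$. They fit in the universe, since
$2^{\ell+2}+n\le n2^{1024d_0}\le m$.

Choose a uniform leaf $V_L$, and extend its name by uniform bits to a string
$X$ of length $\ell$. The query is the string $X10$. The two keys of any
other leaf lie on the same side of it. So its rank parity is
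$\beta=\beta_{V_L}$, and the last bit of its predecessor is $1-\beta$. A
correct answer to either problem therefore reveals $\beta$.

Let $V_r$ be the ancestor of $V_L$ at level $r$. Let $Y_r$ be the $\ell_r$
bits of $X$ that follow $\name(V_r)$, and write $I_r=I_{V_r}$. The first
$I_r-1$ blocks of $Y_r$ form $\pi_{V_r}$. Block $I_r$ consists of the index
of the child $V_{r+1}$ followed by $Y_{r+1}$. We use two properties.
\begin{enumerate}
\item[(P1)] Given all labels, $V_r$ and $Y_r$, the bits of $X$ after $Y_r$
are uniform.
\item[(P2)] Given $V_r=v$, the string $Y_r$ is generated from the labels in
the subtree of $v$ and independent random choices. It is uniform, and for
$r<L$ it is independent of $I_r$.
\end{enumerate}
Property (P1) holds because $\name(V_L)$ is a prefix of $\name(V_r)Y_r$. For
(P2), use downward induction. For each value of $I_r$, the string $Y_r$ is a
concatenation of four independent uniform strings: $\pi_v$, a child index,
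$Y_{r+1}$, and the remaining bits.

\subsection{Some information theoretic facts}
We use the chain rule, data processing, and the following consequence of
Pinsker's inequality; see~\cite{CT}.

\begin{fact}\label{fact:pinsker}
Let $J,U$ be random variables, and let $J'$ have the distribution of $J$ and
be independent of $U$. If $f$ takes values in $[0,1]$, then
$|\E f(J,U)-\E f(J',U)|\le\sqrt{I(J:U)}$.
\end{fact}

The next lemma says that a short summary of the table hides the secret of a
random subproblem.

\begin{lemma}\label{lem:hide}
Fix $r\le L$. Let $\Omega$ consist of the labels at levels $0,\ldots,r-1$ and
some coins that are independent of all labels and of the query. Let $M$ be a
function of the labels and these coins with $H(M\mid\Omega)\le\epsilon k_r$.
Put $J=I_r$ if $r<L$, and $J=\beta$ if $r=L$. Then
\[
I(J:\Omega,M,V_r,Y_r)\le\epsilon .
\]
\end{lemma}
\begin{proof}
For $v$ at level $r$, let $\lambda_v$ be the labels in its subtree. The
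$\lambda_v$ and $\Omega$ are mutually independent. Hence
\[
\sum_vI(\lambda_v:\Omega,M)\le I((\lambda_v)_v:\Omega,M)\le
H(M\mid\Omega)\le\epsilon k_r .
\]
The node $V_r$ is uniform and independent of the labels and coins. By (P2)
and data processing, $I(J,Y_r:\Omega,M\mid V_r)\le\epsilon$. Also by (P2),
$J$ is independent of $(V_r,Y_r)$. Therefore
$I(J:\Omega,M,V_r,Y_r)=I(J:\Omega,M\mid V_r,Y_r)\le\epsilon$.
\end{proof}

\section{Estimating a quantum computation from a sample}\label{sec:sample}
The result of this section does not involve the predecessor problem.

\begin{definition}[Probe circuit]
A {\em probe circuit} with $r$ rounds has an initial unit vector $\phi_0$.
For each round $i=0,\ldots,r-1$ it has mutually orthogonal projectors
$P_{i,j}$, $j\in[s]$, and an isometry $Q_i$. Only the $Q_i$ depend on the
table $T$. We require that $Q_iP_{i,j}$ depends only on $T_j$, and that
$Q_i(1-\sum_jP_{i,j})$ does not depend on $T$. The states of the circuit are
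$\phi_{i+1}=Q_i\phi_i$.
\end{definition}

\begin{lemma}\label{lem:sample}
Fix a probe circuit, a table, rates $p_{i,j}$ with
$0<\rho_i\le p_{i,j}\le1$, and Hermitian operators $A_e$ with
$\sum_eA_e^2\preceq1$. Put
\[
\kappa_i=\max_j\left(\frac1{p_{i,j}}-1\right)\|P_{i,j}\phi_i\|^2,\qquad
R_i=\prod_{i'=i}^{r-1}\frac1{\rho_{i'}} .
\]
Let $\xi_{i,j},\xi'_{i,j}$ be independent bits of mean $p_{i,j}$. Call cell
$j$ sampled if $\xi_{i,j}$ or $\xi'_{i,j}$ is $1$ for some $i$. From the
circuit, the rates, the $A_e$, the bits and the contents of the sampled cells,
one can compute real numbers $f_e$ such that
\[
\left(\E\sum_e\bigl(f_e-\bra{\phi_r}A_e\ket{\phi_r}\bigr)^2\right)^{1/2}
\le2\sum_{i<r}R_i\sqrt{\kappa_i}.
\]
\end{lemma}
\begin{proof}
We replace each round by an unbiased estimate, and then undo the replacements
one round at a time. Define
\[
Z_i=\sum_j\left(\frac{\xi_{i,j}}{p_{i,j}}-1\right)P_{i,j},\qquad
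\widehat Q_i=Q_i(1+Z_i)
=Q_i\Bigl(1-\sum_jP_{i,j}\Bigr)+\sum_j\frac{\xi_{i,j}}{p_{i,j}}Q_iP_{i,j}.
\]
The operator $\widehat Q_i$ involves only sampled cells. We have $\E Z_i=0$.
For a fixed positive semidefinite $C$, independence of the bits gives
\begin{equation}\label{eq:second}
\E[Z_iCZ_i]=\sum_j\left(\frac1{p_{i,j}}-1\right)P_{i,j}CP_{i,j},\qquad
\E[\widehat Q_iC\widehat Q_i^\dagger]=Q_i\bigl(C+\E[Z_iCZ_i]\bigr)Q_i^\dagger .
\end{equation}
The projectors are orthogonal. So the map
$C\mapsto\E[\widehat Q_iC\widehat Q_i^\dagger]$ multiplies both the operator
norm and the trace of $C$ by at most $1/\rho_i$.

Let $\theta_i=\widehat Q_{r-1}\cdots\widehat Q_i\phi_i$, with
$\theta_r=\phi_r$. The trace bound gives $\E\|\theta_i\|^2\le R_i$. Let
\[
\Delta_i=\theta_i-\theta_{i+1}
=\widehat Q_{r-1}\cdots\widehat Q_{i+1}Q_iZ_i\phi_i .
\]
By (\ref{eq:second}), the operator $\E[Z_i\ket{\phi_i}\bra{\phi_i}Z_i]$ has
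norm $\kappa_i$. The norm bound then gives
$\E\ket{\Delta_i}\bra{\Delta_i}\preceq\kappa_iR_i\cdot1$. Hence, for any
random vector $\zeta$ independent of $\Delta_i$,
\begin{equation}\label{eq:cov}
\E\sum_e|\bra\zeta A_e\ket{\Delta_i}|^2
\le\kappa_iR_i\,\E\sum_e\|A_e\zeta\|^2\le\kappa_iR_i\,\E\|\zeta\|^2 .
\end{equation}

Define $\theta'_i,\Delta'_i$ in the same way from the bits $\xi'$, and let
$f_e$ be the real part of $\bra{\theta'_0}A_e\ket{\theta_0}$. Telescoping,
\[
\bra{\theta'_0}A_e\ket{\theta_0}-\bra{\phi_r}A_e\ket{\phi_r}
=\sum_{i<r}\Bigl(\bra{\theta'_i}A_e\ket{\Delta_i}
+\bra{\Delta'_i}A_e\ket{\theta_{i+1}}\Bigr).
\]
By (\ref{eq:cov}), each of the two terms for round $i$ has norm at most
$R_i\sqrt{\kappa_i}$ in the norm $(\E\sum_e|\cdot|^2)^{1/2}$. The triangle
inequality finishes the proof.
\end{proof}

\section{The probe elimination lemma}\label{sec:elim}
Fix an $(s,w,t)$ scheme with deterministic storage, and run it on the
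instance of Section~\ref{sec:hard}. The table $T$ is then a function of the
labels. We spread the computation over $L$ rounds, numbered $0,\ldots,L-1$,
with round $r$ attached to level $r$ of the forest.

\subsection{Postponing probes}
Put $F_i=U_{i+1}O_T$ for $i<t$, and $F_i=1$ for $i\ge t$. In round $r$ we
shall choose a set $B_r\subseteq[s]$ of {\em postponed} addresses. A
{\em history} is a bit string $\eta$, and $|\eta|$ denotes its number of ones.
Start from $\psi_\emptyset=U_0\ket0$. For $\eta\in\{0,1\}^r$ define
\begin{equation}\label{eq:split}
\psi_{\eta0}=\Pi_{B_r}\psi_\eta,\qquad
\psi_{\eta1}=F_{|\eta|}(1-\Pi_{B_r})\psi_\eta .
\end{equation}
Let $\Psi_r=\sum_{\eta\in\{0,1\}^r}\ket\eta\otimes\psi_\eta$. For fixed
$B_r$, the rule (\ref{eq:split}) is an isometry taking $\Psi_r$ to
$\Psi_{r+1}$. It is a round of a probe circuit, with $P_{r,j}=1\otimes\Pi_j$
for $j\notin B_r$ and $P_{r,j}=0$ for $j\in B_r$. In particular $\Psi_r$ is a
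unit vector. Its {\em query weights} are
$\omega_{r,j}=\|(1\otimes\Pi_j)\Psi_r\|^2$.

Put $G_i=F_{t-1}\cdots F_i$ for $i<t$, and $G_i=1$ for $i\ge t$. Then
$G_i=G_{i+1}F_i$ for all $i$, so
$G_{|\eta|}\psi_{\eta0}+G_{|\eta|+1}\psi_{\eta1}=G_{|\eta|}\psi_\eta$.
However the sets $B_r$ are chosen, the true final state is therefore
\begin{equation}\label{eq:sum}
\psi=\sum_{\eta\in\{0,1\}^L}G_{|\eta|}\psi_\eta .
\end{equation}

\subsection{Publishing cells}\label{sec:publish}
For $r<L$ put
\[
\rho_r=2^{-3d_{r+1}},\qquad\Gamma_r=2^{d_r/4},\qquad
\tau_r=\rho_r/\Gamma_r^2 .
\]
By induction on $r$ we define the published information $W_r$, the set $B_r$,
and a rate $p_{r,v,j}\in\{\rho_r,2\rho_r,\ldots,1\}$ for each node $v$ at
level $r$ and each cell $j$. The construction uses random {\em seeds}, which
are independent of one another, of the labels and of the query.

We write $\E_r$ for the conditional expectation given all labels, all seeds,
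$V_r$ and $Y_r$. By (P1), it averages uniformly over the bits of $X$ after
$Y_r$. Given the labels, $(V_r,Y_r)$ determines $(V_{r+1},Y_{r+1})$. Hence
$\E_{r'}\E_r=\E_{r'}$ for $r'\ge r$.

\paragraph{Samples.}
A {\em level $r$ sample} draws, for each $i<r$ and $j\in[s]$, two fresh seeds
uniformly from $\{\rho_i,2\rho_i,\ldots,1\}$. It consists of these seeds,
together with $T_j$ for every $j$ such that one of the seeds for some
$(i,j)$ is at most $\max_vp_{i,v,j}$.

Let $W_0^-$ be empty. For $r\ge1$, let $W_r^-$ consist of $W_{r-1}$ and the
labels at level $r-1$. Let $W_r$ consist of $W_r^-$ and a level $r$ sample.
Let $W_r^+$ consist of $W_r$ and a second level $r$ sample, which is needed
only in the analysis. None of these depends on the query.

\paragraph{Predicted weights.}
Let $r<L$. For a node $v$ at level $r$ and $y\in\{0,1\}^{\ell_r}$, put
\[
q_j(v,y)=\E\bigl[\,\E_r\omega_{r,j}\ \big|\ W_r,\ V_r=v,\ Y_r=y\,\bigr].
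\]
This is a probability vector in $j$, determined by $W_r$, $v$ and $y$. If the
condition has probability zero, take the uniform vector. For a string $\pi$
of $b$ blocks, $0\le b\le h$, let $q_j(v,\pi)$ be the uniform average of
$q_j(v,y)$ over all $y$ that extend $\pi$. Writing $\pi_{\le b'}$ for the
first $b'$ blocks of $\pi$, define
\[
g_j(v,\pi)=\max\Bigl\{\tau_r,\ \max_{0\le b'\le b}q_j(v,\pi_{\le b'})\Bigr\}.
\]

\paragraph{Postponed sets and rates.}
For $1\le b\le h$ let
\[
B_{r,b}=\bigl\{j:\ g_j(V_r,(Y_r)_{\le b})>
\Gamma_r\,g_j(V_r,(Y_r)_{\le b-1})\bigr\},\qquad B_r=B_{r,I_r}.
\]
The sets $B_{r,b}$ are determined by $(W_r,V_r,Y_r)$. As $b$ grows, $g_j$ is
non-decreasing and stays in $[\tau_r,1]$. Since
$\Gamma_r^3\tau_r=\Gamma_r\rho_r>1$,
\begin{equation}\label{eq:two}
\mbox{each $j$ lies in at most two of the sets $B_{r,1},\ldots,B_{r,h}$.}
\end{equation}
Finally, let $p_{r,v,j}$ be the least multiple of $\rho_r$ that is at least
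$\min\{1,\Gamma_r^2g_j(v,\pi_v)\}$. These rates are determined by
$W_{r+1}^-$. This completes the construction.

\subsection{The lemma}
For $r<L$, the quantity that controls the sampling error of round $r$ is
\[
\mu_r=\max_j\left(\frac1{p_{r,V_r,j}}-1\right)
\E_{r+1}\bigl[\one_{j\notin B_r}\,\omega_{r,j}\bigr].
\]

\begin{lemma}[Probe elimination lemma]\label{lem:elim}
Let $0\le r\le L$.
\begin{enumerate}
\item[(a)] With $J$ as in Lemma~\ref{lem:hide},
$I(J:W_r^+,V_r,Y_r)\le2^{-d_r}$.
\item[(b)] Let $A_e$ be Hermitian operators determined by $(W_r,V_r,Y_r)$,
with $\sum_eA_e^2\preceq1$. There are real functions $f_e$ of
$(W_r^+,V_r,Y_r)$ such that
\[
\E\sum_e\bigl(f_e-\E_r\bra{\Psi_r}A_e\ket{\Psi_r}\bigr)^2\le4^{-d_r}.
\]
If the $A_e$ are fixed operators, the $f_e$ can be taken to be functions of
$(W_r,V_r,Y_r)$.
\item[(c)] If $r<L$, then $\E\mu_r\le2\cdot2^{-d_r/4}$.
\end{enumerate}
\end{lemma}
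\begin{proof}
There are three stages. The first counts the published cells and proves (a).
The second derives (b) at level $r$ from (c) at all earlier levels. The third
derives (c) at level $r$ from (b) at level $r$. Parts (b) and (c) then follow
by induction.

\paragraph{Stage 1: few cells are published.}
Fix $i<r$. If $g_j(v,\pi_v)=\tau_i$, then $p_{i,v,j}=\rho_i$. In every case,
\[
p_{i,v,j}\le\rho_i+\Gamma_i^2\sum_{b=0}^{I_v-1}q_j(v,(\pi_v)_{\le b}).
\]
Each $q(v,\cdot)$ is a probability vector, so
$\sum_j\max_vp_{i,v,j}\le\rho_is+\Gamma_i^2hk_i$. We have $sw\le N2^a$ and
$w\le2^a$. Therefore
\[
w\sum_j\max_vp_{i,v,j}\le N2^a\bigl(2^{-3d_{i+1}}+h2^{-d_i/2}\bigr)
\le2N2^{a-3d_r}.
\]
There are at most $r+1$ non-empty samples in $W_r^+$, and each has at most
$2r$ seeds per cell. The expected number of published table bits is thus at
most
\[
4r(r+1)N2^{a-3d_r}\le8L^22^{a-d}\cdot2^{-d_r}k_r\le2^{-d_r}k_r,
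\]
where the last step uses (\ref{eq:param}).

Let $\Omega$ consist of all seeds and the labels at levels $0,\ldots,r-1$.
Let $M$ list the cell contents in $W_r^+$, sample by sample. The addresses in
a sample are determined by $\Omega$ and the contents of the earlier samples.
By the chain rule, $H(M\mid\Omega)\le2^{-d_r}k_r$. Since $W_r^+$ is a
function of $(\Omega,M)$, Lemma~\ref{lem:hide} gives (a).

\paragraph{Stage 2: expectation values can be predicted.}
Use the second level $r$ sample, or the first one if the $A_e$ are fixed.
Condition on the labels, $V_r$, $Y_r$, and all seeds except those of this
sample. The part $\sigma$ of $X$ after $Y_r$ is uniform on strings of a known
length $\ell'$.

For each $\sigma$, the values of $W_r^-$, $V_r$ and $Y_r$ determine the query
and the sets $B_0,\ldots,B_{r-1}$. Regard these sets as fixed, and take the
direct sum over $\sigma$ of the first $r$ rounds of (\ref{eq:split}). This is
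a probe circuit, and its description is determined by $(W_r^-,V_r,Y_r)$. On
the actual table its states are
\[
\phi_i=2^{-\ell'/2}\sum_\sigma\ket\sigma\otimes\Psi_i(\sigma).
\]
They satisfy
\[
\|P_{i,j}\phi_i\|^2=\E_r[\one_{j\notin B_i}\omega_{i,j}],\qquad
\bra{\phi_r}1\otimes A_e\ket{\phi_r}=\E_r\bra{\Psi_r}A_e\ket{\Psi_r}.
\]

Apply Lemma~\ref{lem:sample} with rates $p_{i,j}=p_{i,V_i,j}$, which do not
depend on $\sigma$. Let $\xi_{i,j}$ and $\xi'_{i,j}$ indicate whether the two
seeds for $(i,j)$ are at most $p_{i,j}$. The circuit, the rates and the $A_e$
do not depend on these seeds. Every cell that the lemma samples is published.
So the $f_e$ are functions of the stated variables.

For $i<r$ we have $\E_r=\E_r\E_{i+1}$, and a maximum of averages is at most
the average of the maxima. Hence $\kappa_i\le\E_r\mu_i$. Also
$R_i=2^{3(d_{i+1}+\cdots+d_r)}\le2^{4d_{i+1}}$. Now average over the
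conditioning, and use Minkowski's inequality and (c) for $i<r$. The square
root of the error in (b) is at most
\[
2\sum_{i<r}R_i\sqrt{\E\mu_i}\le2\sqrt2\sum_{i<r}2^{4d_{i+1}-d_i/8}
=2\sqrt2\sum_{i<r}2^{-124d_{i+1}}\le2^{-d_r}.
\]
For $r=0$ the sum is empty and the prediction is exact.

\paragraph{Stage 3: the next round can be sampled.}
Let
\[
\delta=\Bigl(\sum_j\bigl(\E_r\omega_{r,j}-q_j(V_r,Y_r)\bigr)^2\Bigr)^{1/2}.
\]
Apply (b) to the fixed operators $1\otimes\Pi_j$. A conditional expectation
minimises mean square error, so $\E\delta^2\le4^{-d_r}$.

Under $\E_{r+1}$, the first $I_r$ blocks of $Y_r$ are fixed and the other
blocks are uniform. In particular $B_r$ is fixed. For $j\notin B_r$,
\begin{align*}
\E_{r+1}\omega_{r,j}
&\le\E_{r+1}q_j(V_r,Y_r)+\E_{r+1}\delta\\
&=q_j(V_r,(Y_r)_{\le I_r})+\E_{r+1}\delta
\ \le\ \Gamma_r\,g_j(V_r,\pi_{V_r})+\E_{r+1}\delta .
\end{align*}
If $p_{r,V_r,j}=1$, then $j$ contributes $0$ to $\mu_r$. Otherwise
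$p_{r,V_r,j}\ge\Gamma_r^2g_j(V_r,\pi_{V_r})\ge\rho_r$. Thus
$\mu_r\le1/\Gamma_r+(\E_{r+1}\delta)/\rho_r$, and
\[
\E\mu_r\le2^{-d_r/4}+2^{3d_{r+1}-d_r}\le2\cdot2^{-d_r/4}.
\]
This proves (c).
\end{proof}

\paragraph{Remark:}
The postponed sets depend on the table, through the published cells. Stage~2
holds them fixed and draws fresh seeds for {\em all} earlier rounds. This is
what makes the sample independent of the circuit that it estimates.

\medskip
We next show that histories with many postponements have small norm.

\begin{lemma}\label{lem:history}
If a history $\eta$ of length at most $L$ has $z$ zeroes, then
$\E\|\psi_\eta\|^2\le256^{-z}+4\cdot2^{-d/2}$.
\end{lemma}
\begin{proof}
Let $\eta$ have length $r<L$. For $1\le b\le h$ put
\[
\alpha_b=\E_r\|\Pi_{B_{r,b}}\psi_\eta\|^2,\qquad
\widehat\alpha_b=\E[\alpha_b\mid W_r^+,V_r,Y_r]\in[0,1].
\]
Apply Lemma~\ref{lem:elim}(b) to the single operator
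$\ket\eta\bra\eta\otimes\Pi_{B_{r,b}}$. Since a conditional expectation
minimises mean square error, $\E|\alpha_b-\widehat\alpha_b|\le2^{-d}$. By
Lemma~\ref{lem:elim}(a) and Fact~\ref{fact:pinsker},
\[
\E\widehat\alpha_{I_r}\le\frac1h\sum_b\E\widehat\alpha_b+2^{-d/2}
=\frac1h\sum_b\E\alpha_b+2^{-d/2}.
\]
By (\ref{eq:two}), $\sum_b\alpha_b\le2\E_r\|\psi_\eta\|^2$. Since $d\ge21$,
we have $h2^{-d}\le2^{-d/2}$, and so
\[
\E\|\psi_{\eta0}\|^2=\E\alpha_{I_r}
\le\E\widehat\alpha_{I_r}+h2^{-d}
\le\frac1{256}\E\|\psi_\eta\|^2+2\cdot2^{-d/2}.
\]
Also $\|\psi_{\eta1}\|\le\|\psi_\eta\|$. The lemma follows by induction on the
length of $\eta$.
\end{proof}

\section{Optimal lower bounds for predecessor}\label{sec:pred}
We first bound the success probability on the hard instances.

\begin{theorem}\label{thm:dist}
Let $L\ge1$ and $d$ be integers satisfying (\ref{eq:param}), and let
$t\le L/2$. On the distribution of Section~\ref{sec:hard}, every $(s,w,t)$
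quantum cell probe scheme for predecessor or rank parity is correct with
probability at most $\frac12+5\cdot2^{-L}$.
\end{theorem}
\begin{proof}
By averaging, we may fix the coins of the storage scheme. The scheme's answer
gives a guess for $\beta$. Let $\Pi$ project onto the outcomes for which the
guess is $1$. Put
\[
\chi=\sum_{\eta\in\{0,1\}^L:\ |\eta|\ge t}\psi_\eta .
\]

A history of length $L$ with $|\eta|<t$ has more than $L/2$ zeroes. By
Lemma~\ref{lem:history} and $d\ge20L$, it satisfies
$\E\|\psi_\eta\|^2\le2\cdot16^{-L}$. There are at most $2^L$ such histories,
and each $G_i$ is unitary. So (\ref{eq:sum}) and Minkowski's inequality give
$(\E\|\psi-\chi\|^2)^{1/2}\le\sqrt2\cdot2^{-L}$. Therefore
\[
\E\bigl|\|\Pi\psi\|^2-\|\Pi\chi\|^2\bigr|
\le\E\bigl[2\|\psi-\chi\|+\|\psi-\chi\|^2\bigr]\le4\cdot2^{-L}.
\]

We have $\chi=K\Psi_L$, where $K=\sum_{|\eta|\ge t}\bra\eta\otimes1$ and
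$\|K\|^2\le2^L$. Apply Lemma~\ref{lem:elim}(b) to the fixed operator
$2^{-L}K^\dagger\Pi K$, and multiply the estimate by $2^L$. Since $Y_L$ is
empty, we obtain a function $f$ of $(W_L,V_L)$ with
$\E|f-\E_L\|\Pi\chi\|^2|\le2^{L-d}$. Hence
\[
\E\bigl|f-\E_L\|\Pi\psi\|^2\bigr|\le4\cdot2^{-L}+2^{L-d}.
\]
This remains true when $f$ is truncated to $[0,1]$, so we truncate it.

The bit $\beta$ is fixed under $\E_L$. The probability of guessing it
correctly is therefore at most
\[
\E[\beta f+(1-\beta)(1-f)]+4\cdot2^{-L}+2^{L-d}.
\]
By Lemma~\ref{lem:elim}(a) and Fact~\ref{fact:pinsker}, the first term is at
most $\frac12+2^{-d/2}$. Finally, $2^{-d/2}+2^{L-d}\le2^{-L}$.
\end{proof}

\begin{theorem}\label{thm:main}
Every bounded error $(s,w,t)$ quantum cell probe scheme for predecessor or
rank parity, with $s\ge n$, satisfies
\[
t\ \ge\ \frac1{30}\log\frac{\min\{\log n,\log(m/n)\}}{\log(2sw/n)}-3 .
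\]
\end{theorem}
\begin{proof}
If $\log(D/a)<85$ there is nothing to prove. Otherwise put
\[
L=\left\lfloor\frac{\log(D/a)-10}{15}\right\rfloor\ge5,\qquad
d=\lceil a\rceil+20L .
\]
Then $d\le(2+20L)a\le32^La$, so $1024^{L+1}d\le2^{15L+10}a\le D$. Thus
(\ref{eq:param}) holds. Since $\frac12+\frac5{32}<\frac23$,
Theorem~\ref{thm:dist} gives $t>L/2>(\log(D/a)-25)/30$.
\end{proof}

To see where this is tight, we recall two deterministic upper bounds. A
classical probe can be simulated by one quantum probe.

\begin{fact}[\cite{Willard,PT06}]\label{fact:upper}
Let $w\ge\log m$ and $s\ge cn$, for a sufficiently large constant $c$.
Predecessor queries can be answered deterministically with $O(\log\log m)$
probes, and also with $O(\log(2+\log(m/n)/a))$ probes.
\end{fact}

\begin{corollary}
Let $w\ge\log m$ and $s\ge cn$, and fix $\epsilon>0$. The bounded error
quantum cell probe complexity of predecessor searching is
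\begin{enumerate}
\item[(a)] $\Theta\left(\log\left(2+\frac{\log(m/n)}{\log(2sw/n)}\right)\right)$,
if $m=n^{O(1)}$;
\item[(b)] $\Theta(\log\log m)$, if $n^{1+\epsilon}\le m\le2^{(\log n)^{O(1)}}$
and $sw\le n2^{(\log n)^{1-\epsilon}}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The upper bounds are Fact~\ref{fact:upper}. In (a) we have
$D=\Theta(\log(m/n))$, and at least one probe is needed. In (b) we have
$D/a=\Omega((\log n)^\epsilon)$ and $\log\log m=O(\log\log n)$. Both lower
bounds now follow from Theorem~\ref{thm:main}.
\end{proof}

\section{The dynamic problem}\label{sec:dyn}
A dynamic scheme keeps a classical memory of $w$-bit cells with $w$-bit
addresses, whose initial contents are fixed. An insertion may use any
classical or quantum computation, but it changes at most $u\ge1$ cells.
Queries probe the memory as before. We use the standard reduction from the
static problem (see~\cite{PT06}), which needs only to be made reversible.

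\begin{theorem}
If a dynamic scheme over the universe $[m]$ answers predecessor queries with
bounded error using $t$ quantum probes, then
\[
t=\Omega\left(\log\frac{\log m}{\log(2uw)}\right)-O(1).
\]
In particular, $t=\Omega(\log\log m)$ when $u,w=(\log m)^{O(1)}$.
\end{theorem}
\begin{proof}
Let $n=\lfloor\sqrt m\rfloor$. Given $S$ of size $n$, insert its elements one
by one. At most $nu$ cells change. Store their addresses and contents in a
perfect hash table~\cite{FKS}. It has $O(nu)$ cells of $O(w)$ bits, and it
supports lookups with $O(1)$ deterministic probes.

To simulate a quantum probe, reversibly compute the contents of the addressed
memory cell by a lookup. Add the result to the data register, and then
uncompute the lookup. This gives a static $(O(nu),O(w),O(t))$ scheme with the
same error. It has $a=O(\log(2uw))$ and $D=\Theta(\log m)$, so
Theorem~\ref{thm:main} applies.
\end{proof}

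Van Emde Boas' structure~\cite{vEB} matches this bound with
$u=O(\log\log m)$. The uncomputation in the proof is itself not an
address-only operation.

\section{Conclusion and open problems}\label{sec:concl}
We have determined, up to a constant factor, the quantum cell probe
complexity of predecessor searching in polynomial universes, with no
restriction on the form of the probes. It equals the deterministic
complexity.

The main remaining question concerns larger universes. With polynomial space,
do the bounds of~\cite{SV} hold for unrestricted probes? Even a
super-constant bound is open. Our method does not reach this range, because
the published sample must hold fewer than $n$ bits, whereas simulating a
single quantum query can take about $\sqrt s$ classical
ones~\cite{AA}. With linear space, our bound never exceeds $O(\log\log n)$.
It would be interesting to know whether unrestricted quantum schemes also
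need $(\log n)^{\Omega(1)}$ probes for some choice of $m$, as classical
schemes do.

\end{document}
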